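\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\nm}[1]{\|#1\|}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}

\title{Global controllability of the no-slip Navier--Stokes system\\ with one localized scalar control}
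\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper concerns the incompressible Navier--Stokes system in a smooth bounded domain of dimension two or three, with the no-slip boundary condition, driven by a force that has a fixed direction and acts in an arbitrarily small open set. We prove that this single scalar control gives global exact controllability to trajectories, and global approximate controllability, in any positive time. The control is smooth and compactly supported. We use the scheme that Alabau-Boussouira, Coron and Olive devised for quasilinear hyperbolic systems: the system is first steered by fictitious controls, which are then removed by a local Nash--Moser argument. Here the fictitious controls are large and the linearized operator need not be algebraically solvable, so Gromov's theorem is not available. In its place we give a necessary and sufficient condition for a force to be replaceable by a force of fixed direction with no change of the flow outside the control region.
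\end{abstract}

\section{Introduction}

We study the controllability of a viscous incompressible fluid in a bounded domain $\Omega\subset\R^n$, $n\in\{2,3\}$, with no-slip walls, by a force $\theta(t,x)e$. The vector $e$ is fixed and the scalar function $\theta$ is supported in a given small open set. We show that every initial velocity can be driven exactly onto every uncontrolled trajectory, in any time and with no geometric assumption (Theorem \ref{main}).

The known results with a reduced number of components in this setting are local. With all the components, local exact controllability to trajectories is proved in \cite{FGIP}. One component is removed in \cite{FGIP2} when the control region touches the boundary in a suitable way. For an arbitrary region, one component is removed in \cite{CG} for the Stokes system and in \cite{CaG} for the Navier--Stokes system, with the target $0$. In dimension three a scalar control may fail to control the Stokes system \cite{LZ}, but Coron and Lissy \cite{CL} proved that it gives the local null controllability of the nonlinear system. This is the closest earlier result. Nonzero targets are recorded as an open problem in \cite{Mon}, even with $n-1$ components. The absence of global results for localized controls with missing components is pointed out in \cite{Ris}; on the torus, see \cite{Ner} for controls that are not localized and \cite{NR} for localized controls of a degenerate form.

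The question of global controllability is due to J.-L. Lions \cite{Lio}. With all the components it has been answered without boundary \cite{CF,FI2} and with Navier slip conditions \cite{Cor96,CMS}. For no-slip walls, the best published result that we know is \cite{CMSZ}, which treats a rectangle and needs a small additional force in the whole domain. We therefore have to deal with the walls and with the missing components together.

Our strategy comes from Alabau-Boussouira, Coron and Olive \cite{ACO}, who build on the fictitious control method \cite{Cor92,GP} and on \cite{CL}. They first control a quasilinear hyperbolic system with one control per equation. They then regard the removal of the extra controls as an underdetermined equation and solve it with the Nash--Moser theorem of Gromov \cite[Section 2.3.2]{Gro}. That theorem is local, so the initial, final and boundary values are untouched. It requires small fictitious controls and a differential right inverse of the linearized operator. We have neither: in dimension three, the vertical vorticity of the system linearized at rest solves an uncontrolled heat equation.

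In Section \ref{s2} we prove a substitute with the same locality (Theorem \ref{repl}). The linearized operator is algebraically solvable to any order on rapidly oscillating data. The remaining data are cancelled by the quadratic interaction of waves, as in Nash \cite{Nas} and De Lellis and Sz\'ekelyhidi \cite{DS}. Repeating the correction at a fixed frequency, in the spirit of K\"all\'en \cite{Kal}, makes the iteration converge in $C^\infty$.

This removal has exact obstructions, so the fictitious controls must be of a special kind. In Section \ref{s3} we control the system by forces with zero resultant and zero torque at each time. As in the return method \cite{Cor96,Gla}, potential flows carry the fluid to the control region. Ours oscillate, decay exponentially before they reach the wall, and act through their Stokes drift \cite{CLe}. They only reach slightly beyond the control region, but this region can then be enlarged repeatedly, by a saturation argument like that of \cite{AS}. Two analytic lemmas are proved in the appendices. The method gives no useful bound on the size of the control.

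\section{Replacement of a force by a force of fixed direction}\label{s2}

Let $n\in\{2,3\}$. We choose coordinates $x=(x',x_n)$ in which $e=e_n$. We write $(a\otimes b)_{ij}=a_ib_j$ and $(\dv M)_i=\partial_jM_{ij}$, with summation over repeated indices. For a viscosity $\nu\ge0$, set
$$\cL_vU=U_t-\nu\Delta U+\dv(v\otimes U+U\otimes v),\qquad \cN_v(U)=\cL_vU+\dv(U\otimes U).$$
If $u$ solves the Navier--Stokes equations with force $f$ and $\dv U=0$, then $u+U$ solves them with force $f+\cN_u(U)$. Note that
\begin{equation}\label{cocycle}
\cN_v(U+U')=\cN_v(U)+\cN_{v+U}(U').
\end{equation}

\begin{definition}
Let $\cK$ be the space of Killing fields $K(x)=c+Jx$, with $c\in\R^n$ and $J$ skew-symmetric. A compactly supported field $g$ is \emph{balanced} if $\int g\cdot K\,dx=0$ for all $K\in\cK$.
\end{definition}

The divergence of a compactly supported symmetric matrix is balanced. This applies to $\nabla\pi$, and to $\Delta U=\dv(\nabla U+\nabla U^T)$ when $\dv U=0$, if $\pi$ and $U$ have compact support.

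\begin{theorem}\label{repl}
Let $\nu\ge0$ and $Q=I\times B$, where $I$ is a bounded open interval and $B$ an open ball. Let $u\in C^\infty(Q)^n$ and $f\in C_c^\infty(Q)^n$. There exist $U\in C_c^\infty(Q)^n$ and $\pi,\theta\in C_c^\infty(Q)$ such that
\begin{equation}\label{goal}
\dv U=0,\qquad f+\cN_u(U)+\nabla\pi=\theta e,
\end{equation}
if and only if the following conditions hold:
\begin{enumerate}
\item[$(\mathcal H_1)$] $\int f_i(t,x)\,dx=0$ for every $t\in I$ and every $i<n$.
\item[$(\mathcal H_2)$] If $n=3$, then $\iint f\cdot(e\times x)\,dx\,dt=0$.
\end{enumerate}
\end{theorem}

\begin{remark}
No smallness or nondegeneracy is assumed, and the Euler equations are included. Both conditions hold if $f(t)$ is balanced for every $t$.
\end{remark}

\subsection{Reduction to a stress}

A compactly supported divergence-free field has zero integral. Hence the necessity of $(\mathcal H_1)$ follows by integrating the first $n-1$ components of \eqref{goal} in $x$. That of $(\mathcal H_2)$ follows by multiplying \eqref{goal} by $e\times x$ and integrating over $Q$.

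Conversely, assume both conditions. Subtracting a suitable $\theta_0e$ from $f$, we may assume that $f(t)$ is also orthogonal to $e$ and to $x_ie-x_ne_i$, $i<n$. If $n=2$, then $f(t)$ is now balanced. If $n=3$, let $m(t)=\int f\cdot(e\times x)\,dx$ and let $x_0$ be the centre of $B$. Take $Y=\chi(|x-x_0|)\,e\times(x-x_0)\in C_c^\infty(B)^3$ with $\int Y\cdot(e\times x)=1$. By $(\mathcal H_2)$, the field $U_0=-(\int_{-\infty}^tm)Y$ has compact support in $Q$, and $f+\cN_u(U_0)$ is balanced at each time. By \eqref{cocycle} we may replace $u$ by $u+U_0$. So we assume that $f(t)$ is balanced.

It is then classical that $f=\dv R$ with $R\in C_c^\infty(Q)$ symmetric (see for instance \cite{IO}). Indeed, inverting the divergence in $B$ with compact supports gives $f=\dv M$. Since $\int M_{ij}=-\int x_jf_i$ is symmetric, the skew part of $M$ has zero integral. It therefore equals $\partial_kC_{ijk}$, with $C$ compactly supported and skew in $(i,j)$. We take $R_{ij}=\frac12(M_{ij}+M_{ji})+\partial_k(C_{ikj}+C_{jki})$.

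From now on, $h\equiv h'$ means that $h-h'=\nabla\pi+\theta e$ for smooth functions $\pi,\theta$. In each statement below, $\pi$ and $\theta$ satisfy the same support condition as the correctors. We have to solve $\cN_u(U)+\dv R\equiv0$.

\subsection{Algebraic solvability at high frequency}

The vectors $(\eta,-|\eta|^2)$, $\eta\in\R^{n-1}\setminus\{0\}$, span a dense set of lines. We can thus find finitely many of them, $w_i=(\eta_i,-|\eta_i|^2)$ for $1\le i\le m$, such that $\Id$ is interior to the convex cone generated by the $w_i\otimes w_i$. As in \cite{Nas}, there are then smooth positive functions $\Gamma_i$ with
\begin{equation}\label{nash}
\sum_{i=1}^m\Gamma_i(S)^2\,w_i\otimes w_i=S\quad\text{for all symmetric $S$ near }\Id.
\end{equation}
Extend $\eta_i,w_i,\Gamma_i$ periodically to all $i\ge1$. Fix positive numbers $s_1,s_2,\dots$ that are linearly independent over $\mathbb Q$. For a parameter $L\ge2$, define the phases
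$$\vartheta_i=s_i\big(L^6t+L^2(x_n+\eta_i\cdot x')\big).$$
A \emph{frequency} is a finitely supported sequence of integers $k=(k_i)$. We set $\vartheta_k=\sum k_i\vartheta_i$ and $s_k=\sum k_is_i$, so that $s_k\neq0$ for $k\ne0$.

A \emph{wave sum} is a finite formal sum $\sum_ka_k(t,x)e^{i\vartheta_k}$ with smooth coefficients and $a_{-k}=\overline{a_k}$. Its support is the union of the supports of the $a_k$. We say that it is $O(\delta)$ if
$$|\partial^\alpha_{t,x}a_k|\le C_\alpha\,\delta L^{|\alpha|}\quad\text{for all }k,\alpha.$$
In the conclusions below, the constants and the finite sets of frequencies depend only on those in the hypotheses, on $\nu$ and on the integer $j$. They do not depend on $L$. A space derivative of an $O(\delta)$ sum is $O(\delta L^2)$.

\begin{lemma}\label{alg}
Let $V=O(L)$ and $S=O(\delta)$ be wave sums, where $S$ is symmetric and does not contain the frequency $0$. There are a divergence-free $U=O(\delta L^{-4})$ and a symmetric $S'=O(\delta L^{-1})$, supported in $\supp S$, such that
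$$\cL_VU+\dv S\equiv\dv S'.$$
Each frequency of $S'$ is a frequency of $S$, or the sum of a frequency of $S$ and one of $V$.
\end{lemma}

\begin{proof}
Set $\Xi=-L^{-8}\sum_ks_k^{-2}S_ke^{i\vartheta_k}$, so that $\partial_t\partial_n\Xi=S+O(\delta L^{-1})$. The field
$$U=(\dv\dv\Xi)\,e-\partial_n\dv\Xi$$
is divergence free and $O(\delta L^{-4})$, and $U_t\equiv-\dv\partial_t\partial_n\Xi$. We take
$$S'=S-\partial_t\partial_n\Xi-\nu(\nabla U+\nabla U^T)+V\otimes U+U\otimes V.\qedhere$$
\end{proof}

The next lemma allows the frequency $0$.

\begin{lemma}\label{gain}
Let $j\ge0$ be an integer. Let $V=O(L)$ and $S=O(L^{-j})$ be wave sums, with $S$ symmetric. There are a divergence-free $U=O(L^{-j/2})$ and a symmetric $S'=O(L^{-j-1})$, supported within distance $1/L$ of $\supp S$, such that $\cN_V(U)+\dv S\equiv\dv S'$.
\end{lemma}

\begin{proof}
Let $S_0$ be the zero-frequency coefficient of $S$. Lemma \ref{alg} gives $U_1=O(L^{-j-4})$ that cancels $S-S_0$, up to a stress that is $O(L^{-j-1})$.

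Choose $i_0$ such that $V$ and $S$ involve only phases of index at most $i_0$. Let $\chi=O(1)$ be a cut-off function equal to $1$ on $\supp S$ and supported within distance $1/L$ of it. Let $\rho=C_1L^{-j/2}$, with $C_1$ so large that \eqref{nash} applies to $\Id-\rho^{-2}S_0$. For $i_0<i\le i_0+m$, set $a_i=\rho\chi\,\Gamma_i(\Id-\rho^{-2}S_0)=O(L^{-j/2})$. Define
$$\phi=-\sqrt2\sum_i(L^2s_i)^{-2}a_i\cos\vartheta_i,\qquad U_2=\nabla\partial_n\phi-(\Delta\phi)e.$$
Then $\dv U_2=0$, and the form of $U_2$ gives $\partial_tU_2-\nu\Delta U_2\equiv0$. Moreover $U_2=\sqrt2\sum_ia_iw_i\cos\vartheta_i+O(L^{-j/2-1})$. By \eqref{nash},
$$U_2\otimes U_2=\rho^2\chi^2\Id-S_0+T_1+O(L^{-j-1}),$$
where $T_1=O(L^{-j})$ and each frequency of $T_1$ has a nonzero entry of index larger than $i_0$. The divergence of $\rho^2\chi^2\Id$ is a gradient.

The stress $T=T_1+V\otimes U_2+U_2\otimes V$ is $O(L^{1-j/2})$, and its frequencies have the same property as those of $T_1$. This property is preserved when a frequency of $V$ is added. Hence Lemma \ref{alg} can be applied $j+2$ times in succession, starting from $T$. It gives $U_3=O(L^{-j/2-3})$ such that $\cL_VU_3+\dv T$ is equivalent to the divergence of an $O(L^{-j-1})$ stress.

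Take $U=U_1+U_2+U_3$. The only terms not yet counted are those of $U\otimes U-U_2\otimes U_2$, which are $O(L^{-j-3})$.
\end{proof}

We now return to ordinary functions. Write $\nm{\cdot}_k$ for the norm of $C^k(\R^{1+n})$, and $Y_k(v,R)=1+\nm v_k+\nm R_k$.

\begin{proposition}\label{step}
Fix $b\ge1$. There are constants $C(M,k)$ with the following property. Let $L\ge2$, let $0\le j\le M$ be integers, and let $v,R\in C_c^\infty(\R^{1+n})$, with $R$ symmetric, $\nm v_0\le L$ and $\nm R_0\le bL^{-j}$. Then there are a divergence-free $U$ and a symmetric $R'$, smooth and supported within distance $(M+1)/L$ of $\supp R$, such that $\cN_v(U)+\dv R\equiv\dv R'$ and, for all $k$,
\begin{gather}
\nm U_k\le C(M,k)L^{6k-j/2},\qquad Y_k(v+U,R')\le C(M,k)L^{6k}\,Y_k(v,R),\label{st1}\\
\nm{R'}_0\le C(M,M)L^{-M}\,Y_M(v,R).\label{st2}
\end{gather}
\end{proposition}

\begin{proof}
Mollify $v$ and $R$ at scale $1/L$, using a kernel supported in the unit ball whose moments of orders $1,\dots,M$ vanish. This gives $V=O(L)$ and $S=O(L^{-j})$, with $\nm{v-V}_0+\nm{R-S}_0\le CL^{-M}Y_M(v,R)$. Apply Lemma \ref{gain} $M-j$ times, adding each corrector to $V$ and using \eqref{cocycle}. We obtain $U=O(L^{-j/2})$ and $S'=O(L^{-M})$ with $\cN_V(U)+\dv S\equiv\dv S'$. Set
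$$R'=S'+(R-S)+(v-V)\otimes U+U\otimes(v-V).$$
The estimates follow, since an $O(\delta)$ wave sum has $C^k$ norm at most $C\delta L^{6k}$.
\end{proof}

\subsection{Proof of Theorem \ref{repl}}

Let $R_0=R$, and let $F\subset Q$ be a compact neighborhood of $\supp R_0$. Choose $v_0\in C_c^\infty(\R^{1+n})$ equal to $u$ near $F$, and set $b=1+\nm{R_0}_0$. Let $D(M)$ be the largest of the numbers $M+1$, $Y_M(v_0,R_0)$ and $C(M',k)$ for $M',k\le M$.

Take $L_0\ge D(2)^2$ and $L_q=L_0^{13^q}$. Let $M_q\ge2$ be the largest integer with $D(M_q)^{q+2}\le L_q$. Since $L_q^{1/(q+2)}$ increases to infinity, $M_q$ is nondecreasing and tends to infinity. Set $j_0=0$ and $j_{q+1}=\lfloor(M_q-2)/26\rfloor$.

We apply Proposition \ref{step} to $(v_q,R_q)$ with the parameters $(L_q,j_q,M_q)$. It gives $U_q$ and $R_{q+1}$, and we put $v_{q+1}=v_q+U_q$. The hypotheses hold for $q=0$. If they hold up to step $q$, then \eqref{st1} gives
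$$Y_{M_q}(v_q,R_q)\le D(M_q)^{q+1}(L_0\cdots L_{q-1})^{6M_q}\le D(M_q)^{q+1}L_q^{M_q/2}.$$
By \eqref{st2}, $\nm{R_{q+1}}_0\le L_q^{1-M_q/2}\le L_{q+1}^{-j_{q+1}}$. Also $\nm{v_{q+1}}_0\le2L_q\le L_{q+1}$. So they hold at step $q+1$.

The supports grow in total by at most $\sum(M_q+1)/L_q\le\sum L_q^{-1/2}$. They stay in $F$ if $L_0$ is large. For $k\le M_q$ we have $\nm{U_q}_k\le L_q^{1+6k-j_q/2}$, and $j_q\to\infty$. Hence $U=\sum U_q$ converges in every $C^k$, while $R_q\to0$ uniformly. By \eqref{cocycle},
$$\cN_u(U_0+\dots+U_{q-1})+\dv R_0-\dv R_q=-\nabla\pi_q+\theta_qe,$$
with $\pi_q$ and $\theta_q$ supported in $F$. The left-hand side converges in the sense of distributions to the smooth field $H=\cN_u(U)+f$. Integrating the first component in $x_1$, we see that $\pi_q$ converges to $\pi=-\int_{-\infty}^{x_1}H_1$, which is smooth and supported in $F$. Then $\theta_q$ converges to a smooth function $\theta$ supported in $F$, and \eqref{goal} holds. \qed

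\section{The Navier--Stokes system with no-slip walls}\label{s3}

Let $\Omega\subset\R^n$ be a bounded connected open set of class $C^\infty$, and let $\omega\subset\Omega$ be a nonempty open set. After scaling, the viscosity is $1$. We consider
\begin{equation}\label{NS}
\left\{\begin{array}{ll}
u_t-\Delta u+\dv(u\otimes u)+\nabla p=f,\quad\dv u=0&\text{in }(0,T)\times\Omega,\\
u=0&\text{on }(0,T)\times\partial\Omega,\\
u(0)=u^0&\text{in }\Omega.
\end{array}\right.
\end{equation}
Let $C^\infty_{c,\sigma}$ be the space of divergence-free test fields in $\Omega$, and $L^r_\sigma$ its closure in $L^r$. We write $\cX=L^4_\sigma$, $P$ for the Leray projector and $A$ for the Stokes operator.

We recall some standard facts. The semigroup $e^{-tA}$ is bounded and analytic on $L^r_\sigma$ for $1<r<\infty$ \cite{Gig}. In $L^2_\sigma$ one has $D(A^s)\subset H^{2s}$ for $0\le s\le1$, $D(A^{1/2})=H^1_0\cap L^2_\sigma$, and $D(A^s)=H^{2s}\cap L^2_\sigma$ for $s<1/4$ \cite{FM}. As $H^{3/4}\subset L^4$, it follows that
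\begin{equation}\label{sg}
\nm{e^{-tA}P\dv M}_{L^4}\le Ct^{-7/8}\nm M_{L^2}.
\end{equation}
A \emph{strong solution} is a solution $u\in C([0,T];\cX)$ of the Duhamel formula for \eqref{NS}. By \eqref{sg}, it exists locally, is unique, and continues as long as its $L^4$ norm stays bounded. Its existence on $[0,T]$ is stable, with continuous dependence, under small changes of $u^0$ in $\cX$ and of the Duhamel integral of $f$ in $L^\infty(0,T;\cX)$. It is smooth on $(0,T]\times\overline\Omega$ when $f$ is smooth. We refer to \cite{Soh} for this theory.

Here is our main result.

\begin{theorem}\label{main}
Let $e\in\R^n$ be a unit vector, $T>0$ and $u^0\in\cX$.
\begin{enumerate}
\item Let $\bar u$ be any strong solution on $[0,T]$ with zero force. There exists $\theta\in C_c^\infty((0,T)\times\omega)$ such that \eqref{NS} with $f=\theta e$ has a strong solution on $[0,T]$, and $u(T)=\bar u(T)$.
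\item Let $u^1\in\cX$ and $\eps>0$. There exists $\theta\in C_c^\infty((0,T)\times\omega)$ such that \eqref{NS} with $f=\theta e$ has a strong solution on $[0,T]$, and $\nm{u(T)-u^1}_{L^4}<\eps$.
\end{enumerate}
\end{theorem}

\begin{remark}
Data $u^0\in L^2_\sigma$ are also covered. A Leray solution belongs to $H^1_0$ at almost every time, and the theorem can be applied from such a time on.
\end{remark}

\begin{remark}
The function $h=\theta_t+u\cdot\nabla\theta-\Delta\theta$ belongs to $C_c^\infty((0,T)\times\omega)$. Thus, in the Boussinesq system with zero initial temperature, a localized heat source alone controls the velocity globally and brings the temperature back to zero.
\end{remark}

We may assume that $\omega$ is a ball with $\overline\omega\subset\Omega$. We call $f$ \emph{admissible} on an interval $I$ if $f\in C_c^\infty(I\times\omega)^n$ and $f(t)$ is balanced for every $t$. These are our fictitious controls.

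\subsection{Approximate controllability by balanced forces}

\begin{proposition}\label{approx}
For all $T,\eps>0$ and $u^0,u^1\in\cX$, there is an admissible control on $(0,T)$ whose strong solution exists on $[0,T]$ and satisfies $\nm{u(T)-u^1}_{L^4}<\eps$.
\end{proposition}

\subsubsection{Jumps}

Write $u^0\leadsto u^1$ if, for every $\eps>0$, an admissible control steers $u^0$ to within $\eps$ of $u^1$ in some time less than $\eps$. By continuous dependence, this relation is transitive. Let
$$\cE=\{z\in\cX\ :\ u^0\leadsto u^0+z\text{ for all }u^0\in\cX\}.$$
This set is closed, and stable under addition. To prove that $z\in\cE$ it is enough to consider $u^0\in H^1_0\cap\cX$, because we may first let the system evolve freely for a short time.

For an open set $O\subset\Omega$, let $\cF(O)$ be the closure in $\cX$ of $\{Pg:\ g\in C_c^\infty(O)^n\text{ balanced}\}$. Fix a smooth function $\beta$ with $\beta(0)=0$, $\beta(1)=1$ and $\supp\beta'\subset(1/3,2/3)$, and set $\beta_\eps(t)=\beta(t/\eps)$. For the force $\beta_\eps'(t)g$ on $(0,\eps)$, the Duhamel formula and \eqref{sg} give $u(\eps)\to u^0+Pg$ as $\eps\to0$. Hence
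\begin{equation}\label{base}
\cF(\omega)\subset\cE.
\end{equation}

\begin{lemma}\label{split}
Assume that $\cF(O)\subset\cE$. Let $u$ be a strong solution on $[0,\tau]$ whose force satisfies $Pf\in C([0,\tau];\cF(O))$. For every $\eps>0$, an admissible control steers $u(0)$ to within $\eps$ of $u(\tau)$ in a time less than $\tau+\eps$.
\end{lemma}

\begin{proof}
Take a subdivision $(t_i)$ of $[0,\tau]$. Replace the force by the jumps $z_i=\int_{t_{i-1}}^{t_i}Pf\,dt\in\cE$ at the times $t_i$. As the mesh tends to $0$, the sum $\sum_{t_i\le t}e^{-(t-t_i)A}z_i$ converges uniformly to the Duhamel integral of $f$. By \eqref{sg}, the solution with jumps converges uniformly to $u$. Fix a fine subdivision. Each of its finitely many jumps can be realized by an admissible control, as accurately and as quickly as we wish. We conclude by continuous dependence.
\end{proof}

\subsubsection{The drift of oscillating potential flows}

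We write $[X,Y]=(X\cdot\nabla)Y-(Y\cdot\nabla)X$. This field is divergence free if $X$ and $Y$ are. The next lemma is a quantitative form of a classical averaging result \cite{KJ,Liu}.

\begin{lemma}\label{aver}
There is an absolute constant $p$ with the following property. Let $Z$ and $X_j,Y_j$, $1\le j\le m\le\Lambda$, be smooth fields supported in a fixed compact set, with $C^8$ norms at most $\Lambda$. Assume that $B=Z+\sum_j[X_j,Y_j]$ satisfies $\nm B_{C^6}\le C_0$. Let $\mu=\Lambda^{2p+2}$ and
\begin{equation}\label{U0}
U^0(t)=\sum_j\sqrt{2j\mu}\,\big(\cos(j\mu t)X_j+\sin(j\mu t)Y_j\big).
\end{equation}
For large $\Lambda$, the flows of $U^0+Z$ and of $B$ differ on $[0,1]$ by at most $C/\Lambda$ in $C^5$. The threshold for $\Lambda$ and the constant $C$ depend only on $C_0$ and on the compact set.
\end{lemma}

\begin{proof}
Write $U^0=\sum_ic_i(t)V_i$, where the $V_i$ are the $X_j$ and the $Y_j$. Let $\hat c_i=O(\mu^{-1/2})$ be the primitive of $c_i$ with mean zero. Along a trajectory $y(t)$ of $U^0+Z$, an integration by parts gives
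$$\int_0^tU^0(s,y)\,ds=-\sum_{i,l}\int_0^t\hat c_ic_l\,\big((V_l\cdot\nabla)V_i\big)(y)\,ds+O(\Lambda^p\mu^{-1/2}).$$
The mean of $\hat c_ic_l$ is $1$ if $(V_i,V_l)=(X_j,Y_j)$, is $-1$ if $(V_i,V_l)=(Y_j,X_j)$, and is $0$ otherwise. The difference between $\hat c_ic_l$ and its mean has a primitive of size $O(\Lambda/\mu)$. A second integration by parts yields
$$y(t)=y(0)+\int_0^tB(y)\,ds+O(\Lambda^p\mu^{-1/2}).$$
Gronwall's lemma, which involves only the Lipschitz constant of $B$, gives the $C^0$ estimate.

The $5$-jet of a flow is a trajectory of the prolonged vector field. Prolongation is linear and preserves brackets. So the same argument applies, with a larger $p$, in a bounded neighborhood of the jets of the flow of $B$. The resulting estimate shows that the trajectories do not leave this neighborhood.
\end{proof}

\begin{lemma}\label{harm}
Let $k\ge4$ and $\alpha=k+n-2$. Let $\phi_i=|x|^{-\alpha}h_i(x/|x|)$, where $(h_i)$ is a real orthonormal basis of the spherical harmonics of degree $k$. For a skew-symmetric matrix $J$, let $\psi_i=Jx\cdot\nabla\phi_i$. Then
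$$\sum_i[\nabla\phi_i,\nabla\psi_i]=\gamma_k|x|^{-2(k+n)}Jx,$$
where $|\gamma_k|$ is bounded from below by a positive absolute constant.
\end{lemma}

\begin{proof}
Call the sum $S_J(x)$. It is linear in $J$, homogeneous of degree $1-2(k+n)$, and independent of the basis. Hence $S_{gJg^T}(gx)=gS_J(x)$ for $g\in O(n)$. Let $|x|=1$. If $Jx=0$, every reflection fixing $x$ reverses $J$, so $S_J(x)=0$. If $J=v\otimes x-x\otimes v$ with $0\ne v\perp x$, the reflection across $v^\perp$ reverses $J$, so $S_J(x)$ is parallel to $v=Jx$. This proves the formula for some constant $\gamma_k$.

Take $J=e_1\otimes e_2-e_2\otimes e_1$, $R=Jx$, $X_i=\nabla\phi_i$ and $Y_i=\nabla\psi_i$. All integrals below are over the unit sphere. By the symmetry of Hessians,
$$[X_i,Y_i]\cdot R=X_i\cdot(R\cdot\nabla)Y_i-Y_i\cdot(R\cdot\nabla)X_i.$$
Moreover $\int R\cdot\nabla(X_i\cdot Y_i)=0$ and $(R\cdot\nabla)X_i=Y_i+JX_i$. Thus
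$$\gamma_k\int|R|^2=-2\sum_i\int Y_i\cdot(Y_i+JX_i).$$
We have $\int|X_i|^2=\alpha^2+k\alpha$ and $\int|Y_i|^2=(\alpha^2+k\alpha)\int\psi_i^2$. The spherical Laplacian is the sum of the squares of the $\binom n2\le3$ elementary rotation fields, so the average of $\int\psi_i^2$ over $i$ is $k\alpha/\binom n2\ge4$. Therefore $\sum\int|Y_i|^2\ge4\sum\int|X_i|^2$. The Cauchy--Schwarz inequality gives $|\gamma_k|\int|R|^2\ge\sum\int|Y_i|^2\ge1$.
\end{proof}

We now build velocity fields that are almost potential outside a ball and that carry a point just outside this ball to its antipode.

\begin{proposition}\label{drift}
There is $d\in(0,1/4)$ with the following property. Let $\rho<|y|<\rho(1-d)^{-1/2}$ and $\Sigma=\{\rho/2\le|x|\le3\rho\}$. There are times $\eps_N\to0$ and smooth divergence-free fields $U_N,Z_N$, with compact support in $(0,\eps_N)\times\Sigma$, such that:
\begin{enumerate}
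\item $U_N(t)$ is balanced and $U_N=\nabla\pi_N+U_N^\inn+U_N^\out$, where $\pi_N,U_N^\inn,U_N^\out$ are smooth with compact support in $(0,\eps_N)\times\Sigma$. The fields $U_N^\inn$ and $Z_N$ vanish for $|x|\ge\rho$.
\item $(1+\nm{U_N}_0)\nm{U_N^\out}_2\to0$, and $W_N=U_N+Z_N$ satisfies $\nm{W_N}_0\le\eps_N^{-C}$ for some constant $C$.
\item The flow $\Phi_N(t)$ of $W_N$ is such that $\Phi_N(t)-\Id$ is bounded in $C^5(\R^n)$, uniformly in $t$ and $N$, and $\Phi_N(\eps_N)=\Id$. For $\eps_N/3\le t\le2\eps_N/3$ the map $\Phi_N(t)$ does not depend on $t$, and it converges uniformly to a diffeomorphism that sends $y$ to $-y$.
\end{enumerate}
\end{proposition}

\begin{proof}
By dilation we may take $\rho=1$. Choose a skew-symmetric $J$ with $e^Jy=-y$.

\emph{Step 1: the profile.} Let $F\in C^\infty([0,1];[0,1])$ vanish on $[0,1-d]$ and equal $1$ near $|y|^{-2}$. Its Bernstein polynomials
$$F_N(s)=\sum_{m\le dN}F\Big(1-\frac mN\Big)\binom Nm s^{N-m}(1-s)^m=\sum_{(1-d)N\le l\le N}c_ls^l$$
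converge to $F$ in $C^\infty([0,1])$ \cite{Lor}. Their coefficients satisfy
$$\sum_l|c_l|\le\sum_{m\le dN}\binom Nm2^m\le e^{\kappa N},\qquad\kappa=d\log(2e/d).$$
Note that $\kappa\to0$ as $d\to0$. Set $\Lambda=e^{2\kappa N}$, with $N$ large.

\emph{Step 2: the fields.} Let $\chi$ be a radial cut-off function, equal to $1$ for $1\le|x|\le2$ and supported in $\{1-1/N\le|x|\le3\}$, whose derivatives of order $r$ are $O(N^r)$. For $\phi$ harmonic and homogeneous of degree $2-n-k$, set
$$\mathcal T\phi=-k^{-1}\dv\big(\chi(\nabla\phi\otimes x-x\otimes\nabla\phi)\big).$$
This field is divergence free. Since $\dv(\nabla\phi\otimes x-x\otimes\nabla\phi)=-k\nabla\phi$, the difference $\mathcal T\phi-\nabla(\chi\phi)$ is supported in $\supp\nabla\chi$. The field $\mathcal T\phi$ is balanced: it has zero integral, and for skew-symmetric $J'$ we have $\int\mathcal T\phi\cdot J'x=2k^{-1}\int\chi\,J'x\cdot\nabla\phi=0$, because $\chi$ is radial.

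For each $l$ in Step 1, use Lemma \ref{harm} with $k=l-n$. Let $(X_j,Y_j)$ enumerate all the resulting pairs $(\mathcal T\phi_i,\,c_l\gamma_k^{-1}\mathcal T\psi_i)$. There are $O(N^2)$ of them. The $C^r$ norms of normalized spherical harmonics grow polynomially in the degree, and $(1-1/N)^{-N}$ is bounded. Hence the $C^9$ norms of $X_j$ and $Y_j$ are at most $N^Ce^{\kappa N}$ on $\R^n$, and at most $\Lambda2^{-N/2}$ on $\{|x|\ge2\}$. The field $S_N=\sum_j[X_j,Y_j]$ equals $F_N(|x|^{-2})Jx$ for $1\le|x|\le2$. If $d$ is small, it tends to $0$ in $C^8(\{|x|\ge2\})$.

Extend $r\mapsto F_N(r^{-2})$ from $[1,2]$ to a smooth function $G_N$ on $[0,2]$ vanishing on $[0,1/2]$, by a fixed continuous linear extension operator \cite{See}. Define $B_N=G_N(|x|)Jx$ for $|x|\le2$ and $B_N=S_N$ for $|x|\ge1$. Then $Z^0=B_N-S_N$ is smooth, divergence free and supported in $\{1/2\le|x|\le1\}$. The fields $B_N$ converge in $C^8$ to a field $G(|x|)Jx$ with $G=1$ near $|y|$. The time-one map of this limit sends $y$ to $-y$.

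\emph{Step 3: the time scale.} Lemma \ref{aver} applies to $Z^0,X_j,Y_j$, because their $C^8$ norms are at most $\Lambda$ after replacing $\kappa$ by $2\kappa$ in the definition of $\Lambda$, which we do. Let $U^0$ be given by \eqref{U0}, and let $\Phi^0$ be the flow of $U^0+Z^0$. Take $\gamma\in C_c^\infty((0,1);[0,1])$ equal to $1$ on $[1/3,2/3]$. Set $\eps_N=1/\Lambda$, $g(t)=\gamma(t/\eps_N)$ and
$$U_N(t)=g'(t)U^0(g(t)),\qquad Z_N(t)=g'(t)Z^0.$$
Then $\Phi_N(t)=\Phi^0(g(t))$, which gives item 3. For item 1, write each $\mathcal T\phi$ as $\nabla(\chi\phi)$ plus the parts of the remainder in $\{|x|\le1\}$ and in $\{|x|\ge2\}$. Finally,
$$\nm{U_N}_0+\nm{W_N}_0\le\Lambda^{p'},\qquad\nm{U_N^\out}_2\le\Lambda^{p'}2^{-N/2},$$
with $p'$ independent of $d$. We fix $d$ so small that $\Lambda^{2p'}2^{-N/2}\to0$. This gives item 2.
\end{proof}

\subsubsection{Enlargement of the control region}

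Set $(\rot v)_{ij}=\partial_jv_i-\partial_iv_j$, so that $(v\cdot\nabla)v=(\rot v)v+\nabla|v|^2/2$. For a diffeomorphism $\Phi$, let $\Phi^*a=(D\Phi)^T\,a\circ\Phi$. Fix a basis $(K_i)$ of $\cK$. A \emph{moment projection} in a ball is an operator
$$\Pi g=\sum_i\Big(\int g\cdot K_i\Big)b_i,$$
where the $b_i$ are test fields in this ball with $\int b_i\cdot K_j=\delta_{ij}$. The field $g-\Pi g$ is always balanced.

The next lemma, proved in Appendix \ref{A}, says that vorticity is frozen into the flow $\Phi_N$, although $W_N$ is very large.

\begin{lemma}\label{frozen}
Let $\rho,\Sigma,\eps_N,W_N,\Phi_N$ be as in Proposition \ref{drift}, with $\{|x|\le4\rho\}\subset\Omega$. Let $\Pi$ be a moment projection in $\{|x|<\rho/4\}$. Let $h_N$ and $H_N$ be smooth vector and matrix fields, with compact support in $(0,\eps_N)\times\Sigma$, that tend to $0$ uniformly. Let $g\in C_c^\infty(\Omega)^n$ and $f_N(t)=\beta_{\eps_N}'(t)(\Phi_N(t)^*)^{-1}g$. Let $u^0\in H^1_0\cap\cX$. For large $N$, the system
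\begin{equation}\label{veq}
v_t-\Delta v+\dv(v\otimes v)+\nabla q=G-\Pi G,\qquad G=f_N-(\rot v)W_N+h_N+H_Nv,
\end{equation}
with $\dv v=0$, $v|_{\partial\Omega}=0$ and $v(0)=u^0$, has a strong solution on $[0,\eps_N]$. Moreover $v(\eps_N)\to u^0+P(g-\Pi g)$ in $\cX$.
\end{lemma}

\begin{proposition}\label{sat}
We have $\cF(\Omega)\subset\cE$.
\end{proposition}

\begin{proof}
Fix a moment projection $\Pi_0$ in $\omega$. Call an open set $O\subset\Omega$ \emph{active} if $P(g-\Pi_0g)\in\cE$ for all $g\in C_c^\infty(O)^n$. Then $\cF(O)\subset\cE$. By \eqref{base}, $\omega$ is active. By a partition of unity, a union of active sets is active. Let $O$ be the largest active set, and suppose that $O\ne\Omega$.

As $\Omega$ is connected, we can find $x_1\in O$ and $y\in\Omega\setminus O$ such that $r=|y-x_1|$ satisfies $B(x_1,r)\subset O$ and $B(x_1,10r)\subset\Omega$. Put the origin at $(x_1+y)/2$. Then $-y=x_1\in O$ and $\{|x|<|y|\}\subset O$. Apply Proposition \ref{drift} with $\rho$ slightly smaller than $|y|$. There is a neighborhood $O'$ of $y$ such that $\Phi_N(t)(O')\subset O$ for $\eps_N/3\le t\le2\eps_N/3$ and large $N$. Let $g\in C_c^\infty(O')^n$. Then $f_N$ is supported in $O$.

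We drop the index $N$, and set $\mathcal R(V)=V_t-\Delta V+(\rot V)(v+U)$. Use Lemma \ref{frozen} with $h+Hv=-\mathcal R(U^\out)$. This is allowed by item 2 of Proposition \ref{drift}. The field $u=v+U$ solves \eqref{NS} with the force
$$f'=(G-\Pi G)+U_t-\Delta U+\dv(v\otimes U+U\otimes v+U\otimes U),$$
which is balanced at each time. The last term equals $(\rot v)U+(\rot U)(v+U)+\nabla(v\cdot U+|U|^2/2)$. Inserting the decomposition of $U$ and the definition of $G$, we find that $f'$ differs by the gradient of a test function from
$$f''=f_N-\Pi G-(\rot v)Z+\mathcal R(U^\inn).$$
So $f''$ is balanced as well. It is smooth and has compact support in $(0,\eps_N)\times O$. Also $u(0)=u^0$ and $u(\eps_N)=v(\eps_N)$. Lemmas \ref{split} and \ref{frozen} give $P(g-\Pi g)\in\cE$.

The field $\Pi g-\Pi_0g$ is balanced and supported in $O$. Hence $P(g-\Pi_0g)\in\cE$, and $O'$ is active. This contradicts $y\notin O$.
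\end{proof}

\emph{Proof of Proposition \ref{approx}.} An element of $L^{4/3}_\sigma$ that annihilates all balanced test fields is a Killing field. Thus $\cF(\Omega)$ is the annihilator in $\cX$ of the finite-dimensional space $\cK_0=\cK\cap L^{4/3}_\sigma$. By density, $\cX=\cF(\Omega)+C^\infty_{c,\sigma}$.

Let $u^0,u^1\in\cX$ and $\tau>0$. Choose $v^0,v^1\in C^\infty_{c,\sigma}$ with $u^i-v^i\in\cF(\Omega)$. Choose $Y'\in C^\infty_{c,\sigma}$ such that $Y=Y'-\tau^{-1}A^{-1}(v^1-v^0)$ belongs to $\cF(\Omega)$. The smooth path
$$v(t)=v^0+\frac t\tau(v^1-v^0)+Y$$
vanishes on $\partial\Omega$. It solves \eqref{NS} with a force $f$ such that, for $K\in\cK_0$,
$$\int Pf\cdot K=\tau^{-1}\int(v^1-v^0)\cdot K+\int AY\cdot K=0.$$
Here we used that $\dv(v\otimes v)$, and the Laplacian of any element of $C^\infty_{c,\sigma}$, are orthogonal to $K$. By Proposition \ref{sat}, $u^0\leadsto v(0)$ and $v(\tau)\leadsto u^1$. Lemma \ref{split} applies to $v$, and $\tau$ is arbitrary. Hence $u^0\leadsto u^1$ for all $u^0,u^1\in\cX$.

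It remains to adjust the time. Take an admissible control of duration $\tau<T/2$ that steers $0$ to within $\eps$ of $u^1$. It does the same for all states in a neighborhood of $0$. Steer $u^0$, in a time less than $T/2$, so close to $0$ that the free solution stays in this neighborhood until time $T-\tau$. Then apply the first control. \qed

\subsection{Local exact controllability by balanced forces}

Let $\bar u$ be a smooth solution with zero force on $[T_0,T_1]\times\overline\Omega$, where $0<T_1-T_0\le1$. Fix balls $\omega_0\Subset\omega_1\Subset\omega$. Write $\mathbb D\varphi=\frac12(\nabla\varphi+\nabla\varphi^T)$. The linearized system and its adjoint are
\begin{equation}\label{lin}
z_t-\Delta z+\dv(\bar u\otimes z+z\otimes\bar u)+\nabla q=f,\qquad-\varphi_t-\Delta\varphi+\nabla\pi=2(\mathbb D\varphi)\bar u,
\end{equation}
with $z$ and $\varphi$ divergence free and zero on $\partial\Omega$. To obtain balanced controls, we must observe $\varphi$ through $\mathbb D\varphi$ only. The following lemma is proved in Appendix \ref{B}.

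\begin{lemma}\label{obs}
There is $C>0$ such that every solution of the adjoint system on an interval $I=(t_0,t_0+\tau)\subset[T_0,T_1]$ satisfies
$$\nm{\varphi(t_0)}_{L^2}\le e^{C/\tau^4}\nm{\mathbb D\varphi}_{L^2(I;H^1(\omega_0))}.$$
\end{lemma}

\begin{lemma}\label{lincont}
There are constants $c,C,C_m>0$ with the following property. Let $I=(t_0,t_0+\tau)\subset[T_0,T_1]$, $0<\ell\le c\tau$, $z^0\in\cX$ and $K=e^{C/\tau^4}$. There is an admissible control $f$ on $I$, supported in $I\times\omega_1$, such that the solution of \eqref{lin} with $z(t_0)=z^0$ satisfies
$$\nm{z(t_0+\tau)}_{L^4}\le K\ell\,\nm{z^0}_{L^4},\qquad\nm f_m\le C_mK\ell^{-m-4}\nm{z^0}_{L^4}\quad(m\ge0).$$
\end{lemma}

\begin{proof}
The constant $C$ in $K$ may increase from line to line. Let $t_1=t_0+\tau/2$, $I'=(t_0+\tau/6,t_0+\tau/3)$ and $\mathcal H=L^2(I';H^1(\omega_0))$. Let $J_\ell$ be a mollifier in $(t,x)$ at scale $\ell$. Let $\varphi$ be the adjoint solution with $\varphi(t_1)=\varphi^1\in L^2_\sigma$. Parabolic smoothing gives $\nm{\mathbb D\varphi-J_\ell\mathbb D\varphi}_{\mathcal H}\le C\ell\tau^{-C}\nm{\varphi^1}_{L^2}$. By Lemma \ref{obs} on $I'$ and the energy estimate,
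$$\nm{\varphi(t_0)}_{L^2}\le K\nm{J_\ell\mathbb D\varphi}_{\mathcal H}+K\ell\nm{\varphi^1}_{L^2}.$$
By the Hahn--Banach theorem, there are a symmetric $H\in\mathcal H$ and $r\in L^2_\sigma$, with norms at most $K\nm{z^0}_{L^2}$, such that for all $\varphi^1$,
$$(z^0,\varphi(t_0))=(H,J_\ell\mathbb D\varphi)_{\mathcal H}+\ell\,(r,\varphi^1).$$
The first term on the right equals $\iint R:\mathbb D\varphi$, where $R$ is smooth, symmetric and supported within distance $\ell$ of $I'\times\omega_0$. Moreover $\nm R_m\le C_m\ell^{-m-3}\nm H_{\mathcal H}$. The control $f=\dv R$ is admissible, and duality gives $z(t_1)=\ell r$. The free linear evolution over the remaining time $\tau/2$ maps $L^2$ to $L^4$ with norm at most $C\tau^{-1/2}$.
\end{proof}

\begin{proposition}\label{local}
There is $\delta>0$ with the following property. If $\nm{u(T_0)-\bar u(T_0)}_{L^4}<\delta$, there is $f\in C^\infty(\R^{1+n})^n$, supported in $[T_0,T_1]\times\overline{\omega_1}$ and balanced at each time, whose strong solution exists on $[T_0,T_1]$ and satisfies $u(T_1)=\bar u(T_1)$.
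\end{proposition}

\begin{proof}
We iterate in time, as in \cite{LR}. Cut $[T_0,T_1)$ into consecutive intervals $[t_k,t_{k+1})$, $k\ge1$, of length proportional to $k^{-2}$. Let $w=u-\bar u$ and $\delta_k=\nm{w(t_k)}_{L^4}$. On the $k$th interval, use the control $f_k$ of Lemma \ref{lincont} for the datum $w(t_k)$, with $\ell_k=e^{-bk^9}$, where $b$ is a large constant.

By \eqref{sg}, as long as $m_k=\delta_k+\nm{f_k}_{L^1L^4}$ is small, $w$ exists on this interval, is $O(m_k)$ in $L^4$, and differs from the linear solution by $O(m_k^2)$. Hence
$$m_k\le K_k\ell_k^{-4}\delta_k,\qquad\delta_{k+1}\le K_k\ell_k\delta_k+(K_k\ell_k^{-4}\delta_k)^2,\qquad K_k=e^{Ck^8}.$$
Take $b$ so large that $K_k\le\ell_k^{-1/2}/2$. If $\delta_k\le\ell_k^{10}$, then $m_k\le\ell_k^5$ is small and $\delta_{k+1}\le\ell_k^{1/2}\delta_k$. Since $\sum_{i<k}i^9\sim k^{10}/10$, induction shows that, for small $\delta_1$,
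$$\delta_k\le\delta_1\exp\Big(-\frac b2\sum_{i<k}i^9\Big)\le\ell_k^{10}\quad\text{for all }k.$$
Thus $w(t)\to0$ as $t\to T_1$, and $\nm{f_k}_m\to0$ for every $m$. The sum $f=\sum f_k$ is therefore smooth.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

For item 1, choose $0<T_0<T_1<T$ with $T_1-T_0\le1$. The trajectory $\bar u$ is smooth on $[T_0,T_1]\times\overline\Omega$. Use Proposition \ref{approx} on $(0,T_0)$ to come within $\delta$ of $\bar u(T_0)$. Then use Proposition \ref{local} on $(T_0,T_1)$, and no control afterwards. For item 2, use Proposition \ref{approx} on $(0,T)$.

In both cases we obtain an admissible control $f$ on $(0,T)$ and a strong solution $u$ with the required final state. This solution is smooth in $Q=(0,T)\times\omega$, and $f$ satisfies $(\mathcal H_1)$ and $(\mathcal H_2)$. Theorem \ref{repl} provides $U,\pi,\theta$ with compact support in $Q$. Then $u+U$ is a strong solution of \eqref{NS} with force $\theta e$. It has the same initial, boundary and final values as $u$. \qed

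\appendix

\section{Proof of Lemma \ref{frozen}}\label{A}

We drop the index $N$. The terms of $G$ that contain $v$ are linear, of order at most one, with smooth coefficients. So the local theory applies to \eqref{veq}. On its interval of existence, $v$ belongs to $C_tH^1_0\cap L^2_tH^2$, and it is smooth for $t>0$. Suppose that $\nm{v(t)}_{L^4}\le M$ on $[0,t_*]$, where $t_*\le\eps$ and $M\ge1$. All constants below are independent of $N$, $M$ and $t_*$.

Extend $v$, $u^0$ and $G$ by zero. Let $a$ solve the linear parabolic system
\begin{equation}\label{aeq}
a_t-\Delta a+\nabla(a\cdot W)=G-\dv(v\otimes v)\ \text{ in }(0,t_*)\times\R^n,\qquad a(0)=u^0.
\end{equation}
Set $Y=\sup_{[0,t_*]}\nm a_{H^{7/8}}$ and $\lambda(t)=\int_0^t\Pi G\,ds$.

\emph{Step 1: the moments.} Let $\tilde K_i$ be test fields in $\R^n$ equal to $K_i$ near $\overline\Omega$. Multiplying \eqref{aeq} by $\tilde K_i$, we get
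\begin{equation}\label{lam}
\lambda(t)=\sum_i\Big(\int(a(t)-u^0)\cdot\tilde K_i\Big)b_i+O(\eps Y).
\end{equation}
This holds in any norm, since $\lambda$ takes values in a fixed finite-dimensional space.

\emph{Step 2: the vorticity of $v-a$.} Comparing \eqref{veq} and \eqref{aeq} gives
\begin{equation}\label{comp}
v_t-\Delta v+\nabla q'=(a-\lambda)_t-\Delta a\quad\text{in }\Omega.
\end{equation}
Hence $\zeta=\rot(v-a)$ solves the heat equation in the shell $\{\rho/4<|x|<4\rho\}$, with zero initial value. Its $H^{-1}$ norm there is at most $C(M+Y)$. Extend it by zero for $t<0$. Interior estimates for the heat equation bound all its derivatives on $[0,t_*]\times\Sigma$ by constants times $M+Y$. All of them vanish at $t=0$. Taylor's formula gives $|\zeta|\le C_k\eps^k(M+Y)$ on this set, for every $k$. As $|W|\le\eps^{-C}$, we obtain
$$|\zeta W|\le C\eps(M+Y).$$

\emph{Step 3: Lagrangian coordinates.} Adding $(\rot a)W$ to both sides of \eqref{aeq}, we get
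$$a_t+(W\cdot\nabla)a+(DW)^Ta-\Delta a=f_N+r,\qquad r=h+Hv-\zeta W-\dv(v\otimes v),$$
with $\nm r_{H^{-1}}\le C(M^2+\eps Y)$. The pull-back by $\Phi(t)$ of the first three terms is $\partial_t(\Phi^*a)$. So $c=\Phi^*a-u^0-\beta_\eps g$ satisfies
$$c_t-\Delta_\Phi c=\Delta_\Phi(u^0+\beta_\eps g)+\Phi^*r,\qquad c(0)=0,$$
where $\Delta_\Phi=\Phi^*\Delta(\Phi^*)^{-1}$. This operator has a scalar, uniformly elliptic principal part. Its coefficients are bounded in $C^2(\R^n)$, uniformly in $t$ and $N$, because $\Phi-\Id$ is bounded in $C^5$ and $\det D\Phi=1$.

The energy estimates in $L^2$ and $H^1$, for this operator and its adjoint, involve no time derivative of the coefficients. They show that the evolution operator is bounded on $L^2$, and has norm at most $C(t-s)^{-1/2}$ from $L^2$ to $H^1$ and from $H^{-1}$ to $L^2$. By interpolation and composition, its norm from $H^{-1}$ to $H^{7/8}$ is at most $C(t-s)^{-15/16}$. Since $u^0\in H^1(\R^n)$, we conclude that
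\begin{equation}\label{cest}
\nm{c(t)}_{H^{7/8}}\le C\eps^{1/16}(M^2+\eps Y).
\end{equation}
Thus $Y\le C+C\eps^{1/16}(M^2+\eps Y)$. It follows that $Y\le C_1$ for $N\ge N(M)$, with $C_1$ independent of $M$.

\emph{Step 4: the boundary condition.} Put $b=a-\lambda$. The Duhamel formula for \eqref{comp} and an integration by parts in time give
$$v(t)=Pb(t)-\int_0^tAe^{-(t-s)A}Pb(s)\,ds-\int_0^te^{-(t-s)A}P\Delta a(s)\,ds.$$
The projector $P$ maps $H^{7/8}(\Omega)$ into both $L^{9/2}_\sigma$ and $D(A^{1/8})$. So $Ae^{-tA}P$ has norm at most $Ct^{-1}$ from $H^{7/8}$ to $L^{9/2}$, and at most $Ct^{-7/8}$ from $H^{7/8}$ to $L^2$. By H\"older's inequality, its norm into $L^4$ is at most $Ct^{-79/80}$.

Next, $D(A^{9/16})\subset H^{9/8}\cap H^1_0$, and extension by zero maps this space into $H^{9/8}(\R^n)$. By duality, $\nm{A^{-9/16}P\Delta a}_{L^2}\le C\nm a_{H^{7/8}}$. As $D(A^{3/8})\subset L^4$, we get $\nm{e^{-tA}P\Delta a}_{L^4}\le Ct^{-15/16}\nm a_{H^{7/8}}$. Together with \eqref{lam}, these bounds give
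\begin{equation}\label{vest}
\nm{v(t)-P(a(t)-\lambda(t))}_{L^4}\le C\eps^{1/80}(1+Y).
\end{equation}

In particular $\nm{v(t)}_{L^4}\le C_2$ on $[0,t_*]$ for $N\ge N(M)$, with $C_2$ independent of $M$. Take $M=C_2+\nm{u^0}_{L^4}+1$. A continuity argument shows that $v$ exists on $[0,\eps]$. Since $\Phi(\eps)=\Id$, estimate \eqref{cest} gives $a(\eps)\to u^0+g$ in $H^{7/8}$. Then \eqref{lam} gives $\lambda(\eps)\to\Pi g$, and \eqref{vest} concludes the proof. \qed

\section{Proof of Lemma \ref{obs}}\label{B}

We reverse time and take $I=(0,\tau)$, so that $\varphi_t-\Delta\varphi+\nabla\pi=2(\mathbb D\varphi)\bar u$. We must estimate $\varphi(\tau)$. As in \cite{CG}, we apply Carleman estimates to derivatives of the vorticity, and absorb the boundary errors by parabolic smoothing.

\emph{Step 1: the scalar Carleman estimates.} By \cite{FI}, there is $\eta\in C^\infty(\overline\Omega)$, positive in $\Omega$ and zero on $\partial\Omega$, whose critical points lie in $\omega_0$. Extend it smoothly across $\partial\Omega$. For small $c>0$, the function $\eta'=\eta+c$ has the same properties in a slightly larger domain $\Omega'$, and $\eta\le0$ in $\Omega'\setminus\Omega$. Set
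$$\alpha=e^{2\lambda\max\eta'}-e^{\lambda\eta'}>0,\qquad\sigma(t)=\frac{s_0\tau^4}{t^4(\tau-t)^4}.$$
Let $\alpha_*$ be the value of $\alpha$ on $\partial\Omega$. Then $\alpha\le\alpha_*$ in $\Omega$ and $\alpha\ge\alpha_*$ in $\Omega'\setminus\Omega$.

We use the following classical estimates \cite{FI}; for this power of $t(\tau-t)$ and the dependence on $\tau$, see \cite{FGIP}. For a fixed large $\lambda$, all large $s_0$ and all $\tau\le1$, functions $y$ that vanish near $\partial\Omega'$ satisfy
$$\int_0^\tau\!\!\int_{\Omega'}e^{-2\sigma\alpha}\big(\sigma^3|y|^2+\sigma|\nabla y|^2\big)\le C\int_0^\tau\!\!\int_{\Omega'}e^{-2\sigma\alpha}|y_t-\Delta y|^2+C\int_0^\tau\!\!\int_{\omega_0}e^{-2\sigma\alpha}\sigma^3|y|^2.$$
The same inequality holds at each fixed time, without the time integrals and with $\Delta y$ in place of $y_t-\Delta y$. The constant $C$ does not depend on $s_0$ or $\tau$.

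\emph{Step 2: application to the adjoint system.} Let $E=\mathbb D\varphi$, $\zeta=\rot\varphi$ and $y=\nabla\zeta$. In $\Omega$ we have
$$\partial_k\zeta_{ij}=2(\partial_jE_{ik}-\partial_iE_{jk}),\qquad\Delta\varphi=\dv\zeta,$$
$$(\zeta_t-\Delta\zeta)_{ij}=\bar u\cdot\nabla\zeta_{ij}+2E_{ik}\partial_j\bar u_k-2E_{jk}\partial_i\bar u_k.$$
Hence, in $\Omega$,
$$|y|\le C|\nabla E|,\qquad|\Delta E|\le C|\nabla y|,\qquad|y_t-\Delta y|\le C(|\nabla y|+|E|+|\nabla E|).$$
Extend $\varphi$ to a field with compact support in $\Omega'$, by a fixed linear operator that is bounded on every $H^k$. Define $E$ and $y$ from this extension. Apply the parabolic estimate to $y$. Add a small multiple of the elliptic estimate for $E$, multiplied by $\sigma$ and integrated in time. Since $\sigma\ge s_0$, for large $s_0$ the source terms in $\Omega$ are absorbed, and we obtain
\begin{multline}\label{carl}
\int_0^\tau\!\!\int_\Omega e^{-2\sigma\alpha}\sigma^4|E|^2\le C\int_0^\tau\!\!\int_{\omega_0}e^{-2\sigma\alpha}\sigma^4\big(|E|^2+|\nabla E|^2\big)\\
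+C\int_0^\tau e^{-2\sigma\alpha_*}\big(\nm{\varphi_t}_{H^2}^2+\nm\varphi_{H^4}^2+\sigma\nm\varphi_{H^3}^2\big)\,dt.
\end{multline}
The last integral accounts for the source terms in $\Omega'\setminus\Omega$.

\emph{Step 3: absorption.} Parabolic smoothing for the Stokes system with smooth lower order terms gives, for $0<h<t$ and $t-h\le t'\le t-h/2$,
$$\nm{\varphi_t(t)}_{H^2}^2+\nm{\varphi(t)}_{H^4}^2+h^{-1}\nm{\varphi(t)}_{H^3}^2\le Ch^{-3}\nm{\varphi(t')}_{H^1}^2.$$
Take $h=\sigma(t)^{-5/4}$. The function $\sigma^{-1/4}=s_0^{-1/4}t(\tau-t)/\tau$ is $1$-Lipschitz and vanishes at $0$. Hence $h\le t/\sigma(t)$, and $|\sigma(t')-\sigma(t)|\le C$ for $t-h\le t'\le t$. Averaging in $t'$ and using Fubini's theorem, we bound the last integral in \eqref{carl} by
$$C\int_0^\tau e^{-2\sigma\alpha_*}\sigma^{15/4}\nm\varphi_{H^1}^2\,dt.$$
Korn's inequality in $H^1_0$ shows that the left-hand side of \eqref{carl} is at least $c\int_0^\tau e^{-2\sigma\alpha_*}\sigma^4\nm\varphi_{H^1}^2\,dt$. So the error is absorbed if $s_0$ is large, and we fix such an $s_0$.

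The weight $e^{-2\sigma\alpha}\sigma^4$ is bounded, and $1\le\sigma\le C\tau^{-4}$ on $(\tau/4,3\tau/4)$. Therefore
$$\int_{\tau/4}^{3\tau/4}\nm\varphi_{L^2}^2\,dt\le e^{C/\tau^4}\nm{\mathbb D\varphi}^2_{L^2(0,\tau;H^1(\omega_0))}.$$
The energy estimate $\nm{\varphi(\tau)}_{L^2}\le C\nm{\varphi(t)}_{L^2}$ completes the proof. \qed

\begin{thebibliography}{99}
\bibitem{AS} A. A. Agrachev and A. V. Sarychev, \emph{Navier--Stokes equations: controllability by means of low modes forcing}, J. Math. Fluid Mech. 7 (2005).
\bibitem{ACO} F. Alabau-Boussouira, J.-M. Coron and G. Olive, \emph{Internal controllability of first order quasilinear hyperbolic systems with a reduced number of controls}, SIAM J. Control Optim. 55 (2017); arXiv version, 2026.
\bibitem{CaG} N. Carre\~no and S. Guerrero, \emph{Local null controllability of the $N$-dimensional Navier--Stokes system with $N-1$ scalar controls in an arbitrary control domain}, J. Math. Fluid Mech. 15 (2013).
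\bibitem{Cor92} J.-M. Coron, \emph{Global asymptotic stabilization for controllable systems without drift}, Math. Control Signals Systems 5 (1992).
\bibitem{Cor96} J.-M. Coron, \emph{On the controllability of the 2-D incompressible Navier--Stokes equations with the Navier slip boundary conditions}, ESAIM Control Optim. Calc. Var. 1 (1996).
\bibitem{CF} J.-M. Coron and A. V. Fursikov, \emph{Global exact controllability of the 2D Navier--Stokes equations on a manifold without boundary}, Russian J. Math. Phys. 4 (1996).
\bibitem{CG} J.-M. Coron and S. Guerrero, \emph{Null controllability of the $N$-dimensional Stokes system with $N-1$ scalar controls}, J. Differential Equations 246 (2009).
\bibitem{CL} J.-M. Coron and P. Lissy, \emph{Local null controllability of the three-dimensional Navier--Stokes system with a distributed control having two vanishing components}, Invent. Math. 198 (2014).
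\bibitem{CMS} J.-M. Coron, F. Marbach and F. Sueur, \emph{Small-time global exact controllability of the Navier--Stokes equation with Navier slip-with-friction boundary conditions}, J. Eur. Math. Soc. 22 (2020).
\bibitem{CMSZ} J.-M. Coron, F. Marbach, F. Sueur and P. Zhang, \emph{Controllability of the Navier--Stokes equation in a rectangle with a little help of a distributed phantom force}, Ann. PDE 5 (2019).
\bibitem{CLe} A. D. D. Craik and S. Leibovich, \emph{A rational model for Langmuir circulations}, J. Fluid Mech. 73 (1976).
\bibitem{DS} C. De Lellis and L. Sz\'ekelyhidi, \emph{Dissipative continuous Euler flows}, Invent. Math. 193 (2013).
\bibitem{FGIP} E. Fern\'andez-Cara, S. Guerrero, O. Yu. Imanuvilov and J.-P. Puel, \emph{Local exact controllability of the Navier--Stokes system}, J. Math. Pures Appl. 83 (2004).
\bibitem{FGIP2} E. Fern\'andez-Cara, S. Guerrero, O. Yu. Imanuvilov and J.-P. Puel, \emph{Some controllability results for the $N$-dimensional Navier--Stokes and Boussinesq systems with $N-1$ scalar controls}, SIAM J. Control Optim. 45 (2006).
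\bibitem{FM} H. Fujita and H. Morimoto, \emph{On fractional powers of the Stokes operator}, Proc. Japan Acad. 46 (1970).
\bibitem{FI} A. V. Fursikov and O. Yu. Imanuvilov, \emph{Controllability of evolution equations}, Lecture Notes Series 34, Seoul National University, 1996.
\bibitem{FI2} A. V. Fursikov and O. Yu. Imanuvilov, \emph{Exact controllability of the Navier--Stokes and Boussinesq equations}, Russian Math. Surveys 54 (1999).
\bibitem{Gig} Y. Giga, \emph{Analyticity of the semigroup generated by the Stokes operator in $L_r$ spaces}, Math. Z. 178 (1981).
\bibitem{Gla} O. Glass, \emph{Exact boundary controllability of 3-D Euler equation}, ESAIM Control Optim. Calc. Var. 5 (2000).
\bibitem{GP} M. Gonz\'alez-Burgos and R. P\'erez-Garc\'ia, \emph{Controllability results for some nonlinear coupled parabolic systems by one control force}, Asymptot. Anal. 46 (2006).
\bibitem{Gro} M. Gromov, \emph{Partial differential relations}, Springer, 1986.
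\bibitem{IO} P. Isett and S.-J. Oh, \emph{On nonperiodic Euler flows with H\"older regularity}, Arch. Ration. Mech. Anal. 221 (2016).
\bibitem{Kal} A. K\"all\'en, \emph{Isometric embedding of a smooth compact manifold with a metric of low regularity}, Ark. Mat. 16 (1978).
\bibitem{KJ} J. Kurzweil and J. Jarn\'ik, \emph{Limit processes in ordinary differential equations}, Z. Angew. Math. Phys. 38 (1987).
\bibitem{LR} G. Lebeau and L. Robbiano, \emph{Contr\^ole exact de l'\'equation de la chaleur}, Comm. Partial Differential Equations 20 (1995).
\bibitem{Lio} J.-L. Lions, \emph{Exact controllability for distributed systems. Some trends and some problems}, in Applied and Industrial Mathematics (Venice, 1989), Kluwer, 1991.
\bibitem{LZ} J.-L. Lions and E. Zuazua, \emph{A generic uniqueness result for the Stokes system and its control theoretical consequences}, in Partial Differential Equations and Applications, Dekker, 1996.
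\bibitem{Liu} W. Liu, \emph{Averaging theorems for highly oscillatory differential equations and iterated Lie brackets}, SIAM J. Control Optim. 35 (1997).
\bibitem{Lor} G. G. Lorentz, \emph{Bernstein polynomials}, University of Toronto Press, 1953.
\bibitem{Mon} C. Montoya, \emph{Remarks on local controllability for the Boussinesq system with Navier boundary condition}, arXiv:1907.00254.
\bibitem{Nas} J. Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. 60 (1954); \emph{The imbedding problem for Riemannian manifolds}, Ann. of Math. 63 (1956).
\bibitem{Ner} V. Nersesyan, \emph{Approximate controllability of Lagrangian trajectories of the 3D Navier--Stokes system by a finite-dimensional force}, Nonlinearity 28 (2015).
\bibitem{NR} V. Nersesyan and M. Rissel, \emph{Localized and degenerate controls for the incompressible Navier--Stokes system}, arXiv:2212.01221.
\bibitem{Ris} M. Rissel, \emph{Global controllability of Boussinesq channel flows only through the temperature}, arXiv:2411.02200.
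\bibitem{See} R. T. Seeley, \emph{Extension of $C^\infty$ functions defined in a half space}, Proc. Amer. Math. Soc. 15 (1964).
\bibitem{Soh} H. Sohr, \emph{The Navier--Stokes equations: an elementary functional analytic approach}, Birkh\"auser, 2001.
\end{thebibliography}

\end{document}
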